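\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Large data solutions and inviscid limit]{Global solutions and inviscid limit for large data\\ in a hyperbolic-parabolic system\\ arising from a chemotaxis model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the hyperbolic-parabolic system obtained from a Keller-Segel model with singular sensitivity, together with its inviscid version, a genuinely nonlinear $2\times2$ system of conservation laws. We show that the inviscid system propagates a matrix form of Oleinik's one-sided inequality through shocks of any strength. Consequently, every bounded Lipschitz datum away from vacuum, however large, generates a global solution of locally bounded variation. If the datum approaches two arbitrary end states in $L^2$, this solution is unique in its class, and it is the strong limit of the solutions with the physical, degenerate diffusion on every time interval. The anti-derivatives converge at the rate $\nu^{2/3}$.
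\end{abstract}

\maketitle

\section{Introduction and main theorems}

This paper concerns the system
\begin{equation}\label{visc}
\pa_t n-\pa_x(nq)=\nu\,\pa_{xx}n,\qquad \pa_t q-\pa_x n=0,\qquad x\in\R,\ t>0,
\end{equation}
and its limit as the diffusion coefficient $\nu>0$ tends to zero,
\begin{equation}\label{inv}
\pa_t n-\pa_x(nq)=0,\qquad \pa_t q-\pa_x n=0 .
\end{equation}
Our aim is to solve \eqref{inv} and to justify the limit for all time, with no restriction on the size of the solution or of its shocks.

\subsection{Model from chemotaxis}
In the Keller-Segel model \cite{KS}
\[
\pa_t n-\nu\,\pa_{xx}n=-\pa_x\Big(n\frac{\pa_x c}{c}\Big),\qquad \pa_t c=-cn,
\]
cells of density $n>0$ consume a non-diffusing chemical $c>0$ and move up the gradient of $\log c$. The substitution $q=-\pa_x\log c$ gives \eqref{visc}; see \cite{WH}. System \eqref{inv} describes the regime in which chemotaxis dominates random motion. It was also proposed by T\'oth and Werner \cite{TW} as the hydrodynamic equation of a deposition model; see also \cite{TV}.

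\subsection{Shocks and the inviscid limit}
For $n>0$, system \eqref{inv} is strictly hyperbolic and genuinely nonlinear. A jump from $U_-=(n_-,q_-)$ to $U_+=(n_+,q_+)$ is an entropy shock when it satisfies the Rankine-Hugoniot condition and $q_-<q_+$. Each such shock has a traveling wave of \eqref{visc}. The stability of these waves under perturbations of zero mass was studied in \cite{LW,PW}, and that of rarefaction waves in \cite{LL}.

Choi, Kang, Kwon and Vasseur \cite{CKKV} proved that a weak traveling wave is contractive up to a shift, for perturbations of any size and uniformly in $\nu$; see also \cite{CKV}. Estimates of this kind are designed for the inviscid limit. For the barotropic Navier-Stokes equations, they led to the stability of a weak shock among inviscid limits \cite{KV}, and then to the convergence to every small $BV$ solution \cite{ChKV}. In all of these results the limiting solution is small.

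Smallness is the usual hypothesis for systems of conservation laws. Existence \cite{Gl}, stability \cite{BLY} and convergence of artificial viscosity \cite{BB} are known for small total variation, and \cite{GL,CFK} treat $2\times2$ systems with small amplitude. Global $BV$ bounds for large data are known for special systems, such as the isothermal gas \cite{Ni} and Temple systems, whose shock and rarefaction curves coincide \cite{Te,BaBr,HJ}. For the $p$-system with large data, front tracking approximations can develop infinite total variation \cite{BCZ}. Compensated compactness \cite{DiP,CP} allows large data, but it gives convergence only along a subsequence, without uniqueness or a $BV$ bound.

System \eqref{inv} is not a Temple system, and it has a further difficulty. Its convex invariant regions are unbounded, and T\'oth and Werner \cite{TW} ask whether its entropy solutions with bounded data remain bounded at all.

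\subsection{Main results}
For $U=(n,q)$ we introduce the symmetric matrix
\[
\bA(U):=\begin{pmatrix} q& n\\ n& nq\end{pmatrix}.
\]
Inequalities between symmetric matrices are understood in the sense of quadratic forms, and derivatives in the sense of distributions.

\begin{definition}\label{def_adm}
A weak solution $U\in C([0,\infty);L^1_{loc}(\R))$ of \eqref{inv} with $n>0$ is \emph{admissible} if, for each $T>0$, both $U$ and $1/n$ are bounded on $\R\times(0,T)$ and
\begin{equation}\label{adm}
\pa_x\bA(U)\ge -K_T\,\mathbf I\quad\text{on }\R\times(0,T)\quad\text{for some constant }K_T .
\end{equation}
\end{definition}

Condition \eqref{adm} is a matrix version of Oleinik's inequality \cite{Ol}. It forces $q_-<q_+$ at every jump, so all discontinuities are entropy shocks. Since a nonnegative matrix is controlled by its trace, it also bounds the total variation of $U(\cdot,t)$ on unit intervals, uniformly for $t\le T$.

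We consider initial data $U_0=(n_0,q_0)$ such that, for some positive constants $\underline n,Q,K$,
\begin{equation}\label{H1}
\underline n\le n_0\le Q^2,\qquad |q_0|\le Q,\qquad \pa_x\bA(U_0)\ge -K\diag(1,\underline n).
\end{equation}
Every bounded Lipschitz function with $\inf n_0>0$ satisfies \eqref{H1}. The datum may also contain finitely many entropy shocks, of either family and of any strength.

We fix arbitrary end states $U_\pm\in(0,\infty)\times\R$, and a smooth function $\hat U=(\hat n,\hat q)$ with $\hat n>0$ and $\hat U=U_\pm$ for $\pm x\ge1$.

\begin{theorem}\label{thm1}
Let $U_0$ satisfy \eqref{H1}.
\begin{enumerate}
\item System \eqref{inv} has a global admissible solution with initial value $U_0$ such that, for all $t\ge0$,
\begin{equation}\label{oleinik}
\pa_x\bA(U)\ge -K\diag(1,n),\qquad n\ge \underline n\,e^{-Kt}.
\end{equation}
\item If in addition $U_0-\hat U\in L^2(\R)$, this is the only admissible solution with initial value $U_0$, and
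\begin{equation}\label{Linfty}
n\le 4Q^2(1+Kt),\qquad |q|\le Q\big(1+3\sqrt{Kt}\big).
\end{equation}
\end{enumerate}
\end{theorem}

To state the inviscid limit, we associate to a solution of \eqref{visc} or \eqref{inv} two anti-derivatives $\phi$ and $m$, defined up to constants by
\begin{equation}\label{pot}
\pa_x\phi=q,\qquad\pa_t\phi=n,\qquad \pa_x m=n,\qquad \pa_t m=nq+\nu\,\pa_xn .
\end{equation}
Thus $\phi=-\log c$, and $m$ is the cumulative mass. Their initial values are denoted by $\phi_0,m_0$. As in \cite{CKKV}, the relative entropy is
\[
\eta(U|\hat U):=n\log\frac n{\hat n}-(n-\hat n)+\frac{|q-\hat q|^2}{2}.
\]
For data in $\hat U+H^2(\R)$ with positive infimum of the density, \eqref{visc} has a unique global solution (Appendix \ref{app}).

\begin{theorem}\label{thm2}
Let $\bar U=(\bar n,\bar q)$ be an admissible solution of \eqref{inv}, and let $T,E>0$. There exist $C,\delta_*>0$ with the following property. Let $U^\nu$ solve \eqref{visc} with $U_0^\nu\in\hat U+H^2(\R)$ and $\inf n_0^\nu>0$. Assume that
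\begin{equation}\label{data}
\int_\R\eta(U_0^\nu|\hat U)\,dx\le E,\qquad
\delta:=\|\phi_0^\nu-\bar\phi_0\|_{L^\infty}+\|m_0^\nu-\bar m_0\|_{L^\infty}+\nu^{2/3}\le\delta_* .
\end{equation}
Then, for all $t\in[0,T]$ and all intervals $I$ of length one,
\begin{equation}\label{rate}
\int_I\big(|\phi^\nu-\bar\phi|+|m^\nu-\bar m|\big)(x,t)\,dx\le C\delta,
\end{equation}
and on $\R\times[0,T]$,
\begin{equation}\label{rate_sup}
|m^\nu-\bar m|\le C\delta^{1/2},\qquad |\phi^\nu-\bar\phi|\le C\delta^{1/3}.
\end{equation}
Moreover, along any such family with $\nu\to0$ and $\delta=o(\sqrt\nu)$,
\begin{equation}\label{strong}
U^\nu\to\bar U\quad\text{strongly in }L^1_{loc}(\R\times[0,T]).
\end{equation}
\end{theorem}

\begin{remark}\label{rem_moll}
Let $U_0$ be as in Theorem \ref{thm1}(2), and let $U_0^\nu$ be its mollification at scale $\nu$. Then the relative entropy is bounded and $\delta=O(\nu^{2/3})$. Hence the whole family $U^\nu$ converges strongly, through the formation and the interaction of shocks of any size. By \eqref{rate_sup}, the chemical concentrations satisfy $c^\nu/\bar c\to1$ uniformly. We know of no published result giving existence, uniqueness and the physical inviscid limit, for all time and for arbitrarily large smooth data, for a genuinely nonlinear system outside the Temple class.
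\end{remark}

\begin{remark}
Condition \eqref{data} asks for smallness only of the anti-derivatives, so the perturbation $U^\nu_0-\bar U_0$ may have any amplitude. No shift appears in the conclusion. Letting $\nu\to0$ in \eqref{rate} shows that $\bar U$ is Lipschitz stable, in these norms, among all inviscid limits. By Remark \ref{rem_moll}, these limits include the solutions of Theorem \ref{thm1}(2).
\end{remark}

\begin{remark}
We do not treat vacuum, nor initial jumps that produce a centered rarefaction. Uniqueness is proved among admissible solutions and among inviscid limits, not among all bounded entropy solutions. We do not claim that the rate $\nu^{2/3}$ is optimal.
\end{remark}

\noindent{\bf Notations.} We write $z=(x,t)$ and $\langle x\rangle=\sqrt{1+x^2}$. The jump of a quantity $f$ from left to right is $[f]$. Constants $C,c>0$ may vary from one occurrence to the next. Except in the appendix, they never depend on $\nu$ or $\delta$.

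\subsection{Ideas of proof}
The proof does not use the contraction of \cite{CKKV}. It rests on three observations.

First, two states are joined by two entropy shocks exactly when their matrices $\bA$ are ordered, and this relation is transitive. Orderings preserved by wave interactions were used for monotone data by Johnson and Smoller \cite{JS}. Here we reach general data by subtracting the exact rarefying solution $(n,q)=(e^{-Kt},-Kx)$, for which the first inequality in \eqref{oleinik} is an equality. In the resulting variables, Glimm's scheme \cite{Gl} contains only shocks, and no interaction functional is needed.

Second, for any function $S(m,x,t)$, the quantity $\exp((\phi+S)/\nu)$ satisfies a transport equation whose source does not involve $q$ or $\pa_xn$ (Lemma \ref{lem_exp}). This is a partial analogue of the Hopf-Cole transformation \cite{Ho}. It shows that the viscous flow nearly preserves the inequality $\phi+S\le0$ when $S$ is a subsolution of a convex Hamilton-Jacobi equation. We call such an $S$ a barrier. No $L^\infty$ bound on $U^\nu$ is required.

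Third, \eqref{adm} says that $\bar\phi$ is semiconvex in $(x,t)$. This allows us to construct barriers that touch the inviscid solution along its whole graph (Proposition \ref{prop_barrier}). We use the classical representation of subsolutions by minimal actions \cite{Li}. Semiconvexity ensures that minimizing paths do not leave the graph. The barriers bound $\phi^\nu-\bar\phi$ from above only, and the conservation law $\pa_t\phi=\pa_xm$ supplies the missing lower bound. For scalar equations, combining a one-sided inequality with anti-derivative norms is an idea of Tadmor \cite{Ta}.

Section \ref{sec_back} collects the algebraic identities. Section \ref{sec_main} states two propositions and deduces the theorems from them. The first is proved in Section \ref{sec_glimm}, and the second in Sections \ref{sec_barrier} and \ref{sec_est}.

\section{Background}\label{sec_back}

\subsection{Characteristic speeds and symmetry}
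We denote the characteristic speeds of \eqref{inv} by $-b<0<a$, so that
\begin{equation}\label{ab}
n=ab,\qquad q=b-a .
\end{equation}
For a weak solution of \eqref{inv}, relations \eqref{pot} give
\begin{equation}\label{hess}
D^2_{(x,t)}\phi=\pa_x\bA(U).
\end{equation}
So for an admissible solution, $\phi$ and $m$ are Lipschitz on $\R\times[0,T]$, and $\phi+K_T|z|^2/2$ is convex there. Both systems, and admissibility, are invariant under the reflection
\begin{equation}\label{refl}
(n,q,\phi,m)(x,t)\longmapsto(n,-q,\phi,-m)(-x,t).
\end{equation}

\subsection{The Riemann problem for ordered states}

\begin{lemma}\label{lem_riemann}
Let $n_L,n_R>0$ and $\bA(U_L)\le\bA(U_R)$. There exist a state $U_*$ and speeds $\sigma_1<0<\sigma_2$ such that
\begin{gather*}
q_L\le q_*\le q_R,\qquad n_*\ge\max(n_L,n_R),\\
|\sigma_i|\le\max(|q_L|,|q_R|)+\max(\sqrt{n_L},\sqrt{n_R}),
\end{gather*}
and such that the $1$-wave from $U_L$ to $U_*$ and the $2$-wave from $U_*$ to $U_R$ satisfy
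\begin{equation}\label{RH}
[\bA]=[q]\begin{pmatrix}1&-\sigma_i\\-\sigma_i&\sigma_i^2\end{pmatrix}\ge0,\qquad i=1,2 .
\end{equation}
In particular, $-\sigma_i[n]=[nq]$ and $-\sigma_i[q]=[n]$ across each wave.
\end{lemma}

\begin{proof}
For $y\in[q_L,q_R]$, let $\sigma_1(y)<0<\sigma_2(y)$ solve
\[
\sigma_1^2+y\sigma_1=n_L,\qquad \sigma_2^2+y\sigma_2=n_R .
\]
These roots satisfy the stated bound. Set
\[
f(y):=n_L-\sigma_1(y)(y-q_L)-n_R-\sigma_2(y)(q_R-y).
\]
If $q_L=q_R$, the hypothesis forces $n_L=n_R$, so $f(q_L)=0$. Otherwise let $\sigma=-[n]/[q]$, with jumps taken from $U_L$ to $U_R$. We have $[n]^2\le[q][nq]$ and
$[nq]=n_R[q]+q_L[n]=n_L[q]+q_R[n]$. Therefore
\[
\sigma^2+q_L\sigma\le n_R,\qquad \sigma^2+q_R\sigma\le n_L,
\]
which gives $\sigma_1(q_R)\le\sigma\le\sigma_2(q_L)$. It follows that
\[
f(q_L)=[q](\sigma-\sigma_2(q_L))\le0\le[q](\sigma-\sigma_1(q_R))=f(q_R).
\]
In both cases $f$ has a zero $q_*$. Put $\sigma_i=\sigma_i(q_*)$ and
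$n_*=n_L-\sigma_1(q_*-q_L)=n_R+\sigma_2(q_R-q_*)$. Then
\[
n_*q_*-n_Lq_L=(q_*-q_L)(n_L-q_*\sigma_1)=(q_*-q_L)\sigma_1^2,
\]
and the $2$-wave is treated in the same way.
\end{proof}

\subsection{Identities for the viscous system}
In this subsection, $U$ is a solution of \eqref{visc} in the class \eqref{class} of Appendix \ref{app}. In particular, $\phi$ and $m$ are $C^1$, with bounded gradients on bounded time intervals.

\begin{lemma}\label{lem_exp}
Let $S(m,x,t)$ and $S_m$ be of class $C^1$, and set
\[
F:=\exp\Big(\frac{\phi(x,t)+S(m(x,t),x,t)}{\nu}\Big).
\]
Then
\begin{equation}\label{exp}
\begin{gathered}
\nu\big(\pa_tF-\pa_x(F S_m n)\big)=F\,\mathcal E,\\
\mathcal E:=S_t+(1-S_mS_x-\nu S_{mx})\,n-(S_m^2+\nu S_{mm})\,n^2 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{pot},
\begin{align*}
\nu\,\pa_tF&=F\big(n+S_t+S_mnq+\nu S_m\pa_xn\big),\\
\nu\,\pa_x(FS_mn)&=F\big(S_mn(q+S_mn+S_x)+\nu S_m\pa_xn+\nu n(S_{mm}n+S_{mx})\big).
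\end{align*}
Subtract the second line from the first.
\end{proof}

\begin{lemma}\label{lem_crude}
If $|q_0|\le Q$ and $n_0\le Q^2$, then for all $x_0\in\R$ and $t\ge0$,
\[
\int_\R\exp\Big(\frac{\phi-\phi_0+|m-m_0|/Q}{\nu}-\langle x-x_0\rangle\Big)dx\le4\exp\Big(\frac{(3Q+\nu)^2t}{4\nu}\Big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_exp} with $S=k(m-m_0(x))-\phi_0(x)-\nu\langle x-x_0\rangle$ and $k=\pm1/Q$. Then
\[
\mathcal E\le(3+\nu/Q)n-n^2/Q^2\le(3Q+\nu)^2/4 .
\]
Integrate in $x$, use Gronwall's lemma, and add the two inequalities.
\end{proof}

\begin{lemma}\label{lem_entropy}
There is a constant $C$, depending only on $\hat U$, such that
\begin{multline*}
\int_\R\eta(U(t)|\hat U)\,dx+\nu\int_0^t\!\!\int_\R\frac{|\pa_xn|^2}{n}\,dx\,ds\\
\le\int_\R\eta(U_0|\hat U)\,dx+Ct+C\int_{-1}^1\big(|\phi-\phi_0|+|m-m_0|\big)(x,t)\,dx .
\end{multline*}
\end{lemma}

\begin{proof}
Since $\pa_tn=\pa_x\pa_tm$, a direct computation gives
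\[
\pa_t\eta(U|\hat U)=\pa_x\Big(\pa_tm\,\log\frac n{\hat n}-\hat qn\Big)-\nu\frac{|\pa_xn|^2}{n}+\frac{\hat n'}{\hat n}\pa_tm+\hat q'\pa_t\phi .
\]
Integrate over $\R\times(0,t)$, and recall that $\hat U'$ is supported in $[-1,1]$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec_main}

The theorems follow from the next two propositions.

\begin{proposition}\label{prop_exist}
If $U_0$ satisfies \eqref{H1}, then \eqref{inv} has an admissible solution with initial value $U_0$ that satisfies \eqref{oleinik}.
\end{proposition}

In the setting of Theorem \ref{thm2}, we drop the superscript $\nu$ and write
\[
\psi:=\phi-\bar\phi,\qquad M:=m-\bar m .
\]

\begin{proposition}\label{prop_main}
Under the hypotheses of Theorem \ref{thm2}, if $\delta_*$ is small enough, then for all $t\in[0,T]$ and all unit intervals $I$,
\begin{gather}
\int_I(|\psi|+|M|)(x,t)\,dx\le C\delta,\qquad\|M(\cdot,t)\|_{L^\infty}\le C\delta^{1/2},\label{main1}\\
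\int_\R\eta(U(t)|\hat U)\,dx+\nu\int_0^t\!\!\int_\R\frac{|\pa_xn|^2}{n}\,dx\,ds\le C .\label{main2}
\end{gather}
\end{proposition}

\subsection{Proof of Theorem \ref{thm2} from Proposition \ref{prop_main}}
By \eqref{main2}, $\pa_x\psi$ is bounded in $L^2(I)$. Averaging over an interval of length $r\le1$ gives $|\psi|\le C(\delta/r+\sqrt r)$, and we take $r=\delta^{2/3}$. Together with \eqref{main1}, this proves \eqref{rate} and \eqref{rate_sup}.

We turn to \eqref{strong}. Set $u=n-\bar n$ and $w=q-\bar q$, so that
\[
\pa_xM=\pa_t\psi=u,\qquad\pa_x\psi=w,\qquad\pa_tM=nw+\bar qu+\nu\,\pa_xn .
\]
Let $r=\delta^{1/2}\nu^{1/4}$; then $\delta/r\to0$ and $r/\sqrt\nu\to0$. Let $M_r=\max(-r,\min(M,r))$ and $O=\{|M|<r\}$. Fix a function $0\le\zeta\in C_c^\infty(\R\times(0,T))$.

By \eqref{main2} and the Cauchy-Schwarz inequality, the $L^1$ norm of $\pa_xn$ on the support of $\zeta$ is at most $C\nu^{-1/2}$. Since $\bar n$ has locally bounded variation in $x$,
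\begin{equation}\label{u2}
\iint_O\zeta u^2=\iint\zeta u\,\pa_xM_r\le r\iint|\pa_x(\zeta u)|\le Cr\nu^{-1/2}\longrightarrow0 .
\end{equation}
Next, $M_r$ and $\psi$ are Lipschitz, so
\[
\iint\zeta\big(\pa_tM_r\,\pa_x\psi-\pa_xM_r\,\pa_t\psi\big)=-\iint M_r\big(w\,\pa_t\zeta-u\,\pa_x\zeta\big)=O(r).
\]
This identity reads
\[
\iint_O\zeta nw^2=\iint_O\zeta\big(u^2-\bar quw-\nu w\,\pa_xn\big)+O(r).
\]
The function $w$ is bounded in $L^2_{loc}$, and $2|\nu w\,\pa_xn|\le nw^2+\nu^2|\pa_xn|^2/n$. Hence \eqref{main2} and \eqref{u2} give $\iint_O\zeta nw^2\to0$.

By \eqref{main1}, the part of the support of $\zeta$ outside $O$ has measure at most $C\delta/r\to0$. Thus $u\to0$ locally in measure. As $\bar n$ is bounded below, $w\to0$ locally in measure as well. Finally, \eqref{main2} makes $u$ and $w$ uniformly integrable on compact subsets of $\R\times[0,T]$, and \eqref{strong} follows. \qed

\subsection{Proof of Theorem \ref{thm1}}
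Part (1) is Proposition \ref{prop_exist}. For part (2), let $U^\nu$ be the viscous solutions with the mollified data of Remark \ref{rem_moll}. By Theorem \ref{thm2}, they converge to every admissible solution with initial value $U_0$. This proves uniqueness.

To prove \eqref{Linfty}, apply Lemma \ref{lem_crude} to $U^\nu$, use Jensen's inequality on an arbitrary bounded interval, and let $\nu\to0$. We obtain
\[
0\le\phi(x,t)-\phi_0(x)\le\tfrac94Q^2t .
\]
The diagonal entries of \eqref{oleinik} say that $\pa_tn\ge-Kn$ and $\pa_xq\ge-K$. Therefore, for almost every $(x,t)$ and every $\ell>0$,
\begin{align*}
\frac{1-e^{-1}}{K}\,n(x,t)&\le\phi(x,t+1/K)-\phi(x,t)\le\tfrac94Q^2(t+1/K),\\
\pm\ell\,q(x,t)-\tfrac12K\ell^2&\le\phi(x\pm\ell,t)-\phi(x,t)\le Q\ell+\tfrac94Q^2t .
\end{align*}
The first line bounds $n$. The second, with $\ell=2Q\sqrt{t/K}$, bounds $q$. \qed

\section{Proof of Proposition \ref{prop_exist}}\label{sec_glimm}

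\subsection{Removing the rarefactions}
In the variables $V=(N,p):=(e^{Kt}n,\ q+Kx)$, system \eqref{inv} becomes
\begin{equation}\label{Np}
\pa_tN=\pa_x(Np)-Kx\,\pa_xN,\qquad\pa_tp=e^{-Kt}\pa_xN .
\end{equation}
At a point $(x,t)$, a value $V$ represents the state $U=(e^{-Kt}N,\ p-Kx)$. For two values $V,V'$, with jumps taken from $V$ to $V'$, set
\[
\bD(V,V';x,t):=\begin{pmatrix}[p]&[N]\\ {[N]}&e^{Kt}\big([Np]-Kx[N]\big)\end{pmatrix}.
\]
This matrix equals $\bA(U')-\bA(U)$ multiplied on both sides by $\diag(1,e^{Kt})$. So $\bD\ge0$ if and only if the two states represented at $(x,t)$ are ordered. At a fixed point, $\bD$ is additive along a chain of values. Moreover,
\begin{equation}\label{mono}
\bD(V,V';x,t)\ge0,\quad t'\ge t,\quad(x'-x)[N]\le0\quad\Longrightarrow\quad\bD(V,V';x',t')\ge0 .
\end{equation}
Indeed, only the last entry changes, and it does not decrease.

\subsection{The scheme}
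Let $J$ be a positive integer, and set
\[
h=\frac{Q}{KJ},\qquad x_j=jh,\qquad y_j=x_j+\frac h2,\qquad T_0=\frac1{30K},\qquad Q_i=11^iQ .
\]
We divide the $i$-th stage $[iT_0,(i+1)T_0]$, $i\ge0$, into $11^iJ$ steps of length $\Delta t=h/(30Q_i)$, and we call $t_k$ the resulting times. We construct values $V_j^k=(N_j^k,p_j^k)$ for the cells $(y_{j-1},y_j)$. Write $n_j^k=e^{-Kt_k}N_j^k$ and $q_j^k=p_j^k-Kx_j$. We shall maintain the two properties
\begin{gather}
\bD(V_j^k,V_{j+1}^k;y_j,t_k)\ge0,\label{chain}\\
|q_j^k|\le2Q_i,\qquad\underline n\,e^{-Kt_k}\le n_j^k\le121\,Q_i^2\qquad\text{during stage }i.\label{bounds}
\end{gather}

Take the right-continuous representative of $U_0$, and set $V_j^0=(n_0(x_j),\,q_0(x_j)+Kx_j)$. Then \eqref{chain} holds for $k=0$, because \eqref{H1} gives
\[
\bD(V_j^0,V_{j+1}^0;y_j,0)=\bA(U_0(x_{j+1}))-\bA(U_0(x_j))+Kh\diag\Big(1,\frac{n_0(x_j)+n_0(x_{j+1})}2\Big)\ge0 .
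\]

Suppose that \eqref{chain} and \eqref{bounds} hold at the beginning $t_k$ of a step of stage $i$. Apply Lemma \ref{lem_riemann} to the states represented by $V_j^k$ and $V_{j+1}^k$ at $(y_j,t_k)$. Let $W_j$ represent the middle state, and let $\sigma_{1,j}<0<\sigma_{2,j}$ be the speeds. Since $Kh\le Q_i$, the speeds are less than $15Q_i$ in absolute value, so $|\sigma|\Delta t<h/2$. With independent random variables $\vartheta_k$, uniform on $(0,1)$, define
\[
V_j^{k+1}:=\begin{cases}W_{j-1}&\text{if }\vartheta_kh<\sigma_{2,j-1}\Delta t,\\ W_j&\text{if }(1-\vartheta_k)h<|\sigma_{1,j}|\Delta t,\\ V_j^k&\text{otherwise.}\end{cases}
\]

$\bullet$ {\it Proof of \eqref{chain} at $t_{k+1}$.} Consider the chain
\begin{equation}\label{five}
W_{j-1},\quad V_j^k,\quad W_j,\quad V_{j+1}^k,\quad W_{j+1}.
\end{equation}
Its first link is a $2$-wave at $y_{j-1}<y_j$, and has $[N]\le0$. Its last link is a $1$-wave at $y_{j+1}>y_j$, and has $[N]\ge0$. The other two links are waves at $y_j$. By \eqref{RH} and \eqref{mono}, all four links satisfy $\bD(\cdot,\cdot\,;y_j,t_{k+1})\ge0$. Now $V_j^{k+1}$ is one of the first three terms of \eqref{five}, and $V_{j+1}^{k+1}$ is one of the last three. Additivity gives \eqref{chain}.

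$\bullet$ {\it Proof of \eqref{bounds} at $t_{k+1}$.} Lemma \ref{lem_riemann} gives $N_j^{k+1}\ge N_j^k$, which proves the lower bound.

For the upper bounds, mark the values at the start of stage $i$ by a circle. They satisfy $|q_j^\circ|\le Q_i$ and $n_j^\circ\le Q_i^2$, by \eqref{H1} if $i=0$ and by \eqref{bounds} for the previous stage otherwise. Across each wave we have $[p]\ge0$ and $[N]=-e^{Kt_k}\sigma[p]$. Since $e^{KT_0}\le2$, both $p$ and
\[
Z:=e^{-KiT_0}N+30Q_i\,p
\]
are nondecreasing along \eqref{five}. Hence $p_{j-1}^k\le p_j^{k+1}\le p_{j+1}^k$ and $Z_j^{k+1}\le Z_{j+1}^k$.

If $t_{k+1}$ is reached after $l$ steps of the stage, then $Klh\le Q_i$, and
\[
p^\circ_{j-l}\le p_j^{k+1}\le p^\circ_{j+l},\qquad Z_j^{k+1}\le Z^\circ_{j+l}.
\]
We conclude that $|q_j^{k+1}|\le Q_i+Klh\le2Q_i$ and
\[
n_j^{k+1}\le n^\circ_{j+l}+30Q_i\big(p^\circ_{j+l}-p^\circ_{j-l}\big)\le Q_i^2+30Q_i\cdot4Q_i=121\,Q_i^2 .
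\]

\subsection{Convergence}
Let $V^h=V_j^k$ on $(y_{j-1},y_j)\times[t_k,t_{k+1})$. On compact sets, $V^h$ is bounded independently of $h$ and of the random variables. The function $p$ is monotone in $x$, and $|[N]|\le C[p]$ across each wave. So the total strength of the waves in a bounded interval is bounded, and locally $\sum_jh|V_j^{k+1}-V_j^k|\le Ch$. By Helly's theorem, every sequence of such functions with $h\to0$ has a subsequence converging in $L^1_{loc}(\R)$ for each $t$. The limit $V$ is locally Lipschitz in time with values in $L^1_{loc}$, and it takes the right initial value.

The consistency argument is Glimm's. Given the past, the expectation of $V_j^{k+1}-V_j^k$ is
\[
-\frac{\Delta t}{h}\Big(\sigma_{2,j-1}(V_j^k-W_{j-1})+\sigma_{1,j}(W_j-V_j^k)\Big).
\]
By \eqref{RH}, with jumps taken from $V_j^k$ to $V_{j+1}^k$,
\[
-\sigma_{1,j}(W_j-V_j^k)-\sigma_{2,j}(V_{j+1}^k-W_j)=\big([Np]-Ky_j[N],\ e^{-Kt_k}[N]\big)=:\mathcal F_j^k .
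\]
The vectors $\mathcal F^k_j$ are the atoms of the right-hand side of \eqref{Np} evaluated on $V^h(\cdot,t_k)$. Thus, for $\zeta\in C_c^\infty(\R\times(0,\infty))$,
\[
\sum_{j,k}h\,\zeta(x_j,t_k)(V_j^{k+1}-V_j^k)=\sum_{j,k}(t_{k+1}-t_k)\,\zeta(y_j,t_k)\,\mathcal F_j^k+O(h)+\sum_k\xi_k .
\]
Here the $\xi_k$ are martingale differences with $|\xi_k|\le Ch$, and only $O(1/h)$ of them are nonzero. Hence $\mathbb E|\sum_k\xi_k|^2\le Ch$. Along $J=2^l$, this sum tends to zero almost surely, for all $\zeta$ in a countable dense family. For such a realization, the limit $V$ solves \eqref{Np}, so the corresponding $U$ solves \eqref{inv}.

Finally, \eqref{chain} passes to the limit in distributions for each $t$, and gives
\[
\begin{pmatrix}\pa_xp&\pa_xN\\ \pa_xN&e^{Kt}\big(\pa_x(Np)-Kx\,\pa_xN\big)\end{pmatrix}\ge0 .
\]
Multiplying on both sides by $\diag(1,e^{-Kt})$, we get $\pa_x\bA(U)+K\diag(1,n)\ge0$. Together with \eqref{bounds}, this shows that $U$ is admissible and satisfies \eqref{oleinik}. \qed

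\section{Barriers along an admissible solution}\label{sec_barrier}

Write $k=S_m>0$ and $\alpha=-S_x$. If the terms containing $\nu$ are dropped, the maximum over $n\ge0$ of the source $\mathcal E$ in \eqref{exp} is
\[
S_t+\frac{(1+k\alpha)_+^2}{4k^2}=S_t+\frac14\Big(\frac1k+\alpha\Big)_+^2 .
\]
We shall construct $S$ so that this quantity is almost nonpositive, and so that $\phi+S$ vanishes on the solution $\bar U$.

Fix an admissible solution $\bar U$ and $T>0$, and let $\Sigma=\R\times[0,T+1]$. All bounds on $\bar U$ in this section refer to $\R\times[0,T+2]$. There $D^2\bar\phi\ge-K_1\mathbf I$ with $K_1\ge0$, by \eqref{hess}. Choose $\rho_0>0$ such that $2b(\bar U)\ge\rho_0$, and set
\[
\chi(\rho):=\begin{cases}\rho^2/4,&\rho\ge\rho_0,\\ (\rho_0^2/4)\,e^{2(\rho-\rho_0)/\rho_0},&\rho\le\rho_0.\end{cases}
\]
Then $\chi\in C^{1,1}_{loc}$ and $\chi(\rho)\ge\rho_+^2/4$. Both $\chi'$ and $\chi''$ have positive lower bounds on compact sets.

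\begin{proposition}\label{prop_barrier}
There exist $\kappa\in(0,1)$, $d_1,\Lambda_0>0$ and a Lipschitz function $S:\R\times\Sigma\to\R$ such that
\begin{equation}\label{S1}
S(\bar m(z),z)=-\bar\phi(z),\qquad\kappa\le S_m\le\kappa^{-1}\quad\text{a.e.},
\end{equation}
and
\begin{equation}\label{S2}
S_t+\chi\Big(\frac1{S_m}-S_x\Big)\le\Lambda_0\big(m-\bar m(z)\big)\quad\text{a.e. in }\{0<m-\bar m(z)<d_1\}.
\end{equation}
\end{proposition}

\begin{proof}
We first construct the inverse $m=\mu(s,z)$ of the relation $s=S(m,z)$. Its domain is
\[
\Omega:=\{(s,z)\in\R\times\Sigma:\ d(s,z)\ge0\},\qquad d(s,z):=s+\bar\phi(z).
\]

\noindent{\it Step 1: The Lagrangian.} For $\pi\in\R^3$ with $\pi_1>0$, set
\[
g(\pi):=\pi_1\chi(\rho)-\pi_3,\qquad\rho=\pi_1+\frac{\pi_2}{\pi_1},\qquad\Gamma:=e^g-1 .
\]
To a state $U$ we associate the vector $\pi(U):=(a,\ n+aq,\ nq+an)$. By \eqref{ab}, it has $\rho=2b$ and $\pi_3=ab^2$. Hence
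\begin{equation}\label{g0}
\Gamma(\pi(\bar U))=0 .
\end{equation}
Let $\mathcal B\subset\{\pi_1\ge2\kappa_0\}$, $\kappa_0>0$, be a compact box containing all the values of $\pi(\bar U)$. Let $\mathcal B'$ be its closed $\kappa_0$-neighborhood.

Since $\pi_1\rho=\pi_1^2+\pi_2$, we have
\[
D^2g=\pi_1\chi''\,\nabla\rho\otimes\nabla\rho+2\chi'\,e_1\otimes e_1 .
\]
This form is positive definite in the first two variables, and $\pa_{\pi_3}g=-1$. So $D^2\Gamma=e^g(D^2g+\nabla g\otimes\nabla g)$ is uniformly positive definite on $\mathcal B$. Consequently, the convex function
\[
L_0(\xi):=\max_{\pi\in\mathcal B}\big(\pi\cdot\xi-\Gamma(\pi)\big),\qquad\xi\in\R^3,
\]
has a Lipschitz gradient. Let $R\ge2/\kappa_0$ be larger than the Lipschitz constant of $\Gamma$ on $\mathcal B'$, and set
\[
L(\xi):=L_0(\xi)+(|\xi|-R)_+^2 .
\]
The function $L$ is convex, it grows quadratically, and $D^2L\le C_L\mathbf I$ for some $C_L$.

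We claim that, for $\pi\in\R^3$ and $0\le\theta\le1$,
\begin{equation}\label{dual}
\pi\cdot\xi\le L(\xi)+\theta\ \text{ for all }|\xi|\le R\quad\Longrightarrow\quad\pi\in\mathcal B'\ \text{ and }\ g(\pi)\le\theta .
\end{equation}
Indeed, the minimax theorem gives $\pi'\in\mathcal B$ with $R|\pi-\pi'|+\Gamma(\pi')\le\theta$. As $\Gamma>-1$, we have $|\pi-\pi'|\le2/R\le\kappa_0$. Then
$g(\pi)\le\Gamma(\pi)\le\Gamma(\pi')+R|\pi-\pi'|\le\theta$.

\medskip
\noindent{\it Step 2: Curves on the graph.} Let $z:[0,\ell]\to\Sigma$ be Lipschitz, and let $\gamma=(-\bar\phi(z),z)$. We claim that
\begin{equation}\label{graph}
\bar m(z(\ell))-\bar m(z(0))\le\int_0^\ell L_0(\dot\gamma)\,d\tau .
\end{equation}
By Fubini's theorem, almost every $e\in(0,1)^2$ has the following property. For almost every $\tau$, the functions $\bar\phi$ and $\bar m$ are differentiable at $z(\tau)+e$, with gradients $(\bar q,\bar n)$ and $(\bar n,\bar n\bar q)$. For such $e$, put $\gamma_e=(-\bar\phi(z+e),z+e)$. The chain rule and \eqref{g0} give
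\[
\frac d{d\tau}\bar m(z+e)=\pi\big(\bar U(z+e)\big)\cdot\dot\gamma_e\le L_0(\dot\gamma_e).
\]
So \eqref{graph} holds for the translated curve.

Take a sequence of such vectors $e_j\to0$. Let $\tau\in(0,\ell)$ be a point where the above differentiability holds for all $j$, and where $z$ and $\bar\phi\circ z$ are differentiable. By semiconvexity, any cluster point $\omega$ of $\nabla\bar\phi(z(\tau)+e_j)$ satisfies
\[
\bar\phi(z')\ge\bar\phi(z(\tau))+\omega\cdot(z'-z(\tau))-\tfrac12K_1|z'-z(\tau)|^2\qquad\text{for }z'\in\Sigma .
\]
Taking $z'=z(\tau')$, with $\tau'\to\tau$ from both sides, we find $\omega\cdot\dot z(\tau)=(\bar\phi\circ z)'(\tau)$. Thus $\dot\gamma_{e_j}\to\dot\gamma$ boundedly almost everywhere, and \eqref{graph} follows.

\medskip
\noindent{\it Step 3: Leaving the graph does not lower the action.} By a \emph{path} we mean an $H^1$ curve $\gamma=(s,z):[0,\ell]\to\Omega$ with $|\dot z|\le R$. Set
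\[
A_0:=\tfrac12K_1R^2+1,\qquad\Lambda_1:=C_LA_0^2+1,\qquad\mathcal A(\gamma):=\int_0^\ell\big(L(\dot\gamma)+\Lambda_1d(\gamma)\big)\,d\tau .
\]
We claim that every path with both endpoints in $\{d=0\}$ satisfies
\begin{equation}\label{compat}
\bar m(z(\ell))-\bar m(z(0))\le\mathcal A(\gamma).
\end{equation}
By the direct method, we may assume that $\gamma$ minimizes $\mathcal A$ among paths with the same $\ell$ and the same endpoints. In view of \eqref{graph}, it suffices to show that $d(\gamma)\equiv0$.

Suppose that $d\circ\gamma$ has a positive maximum at $\tau_0$. Then there are arbitrarily short intervals $[\tau_1,\tau_2]\ni\tau_0$, with $\tau_1<\tau_2$, such that
\[
d(\gamma(\tau))\ge d(\gamma(\tau_1))=d(\gamma(\tau_2))=:d_*\qquad\text{for }\tau\in[\tau_1,\tau_2].
\]
This is clear if $d\circ\gamma$ is constant on one side of $\tau_0$. Otherwise, take the component containing $\tau_0$ of a superlevel set just below the maximum.

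Let $\gamma^{lin}$ be the affine interpolation between $\gamma(\tau_1)$ and $\gamma(\tau_2)$. On $[\tau_1,\tau_2]$, replace $\gamma$ by
\[
\gamma^*(\tau):=\gamma^{lin}(\tau)-A_0(\tau-\tau_1)(\tau_2-\tau)\,e_1 .
\]
If the interval is short, then $d(\gamma^*)>0$, so the result is again a path. The function $d$ is affine in $s$ and semiconvex in $z$. Therefore
\[
d(\gamma^*)\le d_*+\big(\tfrac12K_1R^2-A_0\big)(\tau-\tau_1)(\tau_2-\tau)\le d(\gamma)-(\tau-\tau_1)(\tau_2-\tau).
\]
On the other hand, $\dot\gamma^*-\dot\gamma^{lin}$ has mean zero. Taylor's formula and Jensen's inequality give
\[
\int_{\tau_1}^{\tau_2}L(\dot\gamma^*)\le(\tau_2-\tau_1)L(\dot\gamma^{lin})+\frac{C_LA_0^2}{6}(\tau_2-\tau_1)^3\le\int_{\tau_1}^{\tau_2}L(\dot\gamma)+\frac{C_LA_0^2}{6}(\tau_2-\tau_1)^3 .
\]
Altogether, the action decreases by at least $(\tau_2-\tau_1)^3/6$. This contradiction proves \eqref{compat}.

\medskip
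\noindent{\it Step 4: The minimal action.} For $X\in\Omega$, let $\mu(X)$ be the infimum of $\bar m(z(0))+\mathcal A(\gamma)$ over all $\ell\ge0$ and all paths from $\{d=0\}$ to $X$. When $d(X)\le1$, the segment parallel to $e_1$ between $X$ and $\{d=0\}$, run at unit speed in either direction, has action at most $Cd(X)$. Using this segment as a competitor bounds $\mu$ from above. Appending it to an arbitrary path and using \eqref{compat} bounds $\mu$ from below. Thus
\begin{equation}\label{trace}
|\mu(s,z)-\bar m(z)|\le Cd(s,z)\qquad\text{when }d(s,z)\le1 .
\end{equation}

Let $X$ be an interior point of $\Omega$ and $|\xi|\le R$. Appending a short segment to a path gives
\[
\mu(X+\tau\xi)\le\mu(X)+\tau L(\xi)+\Lambda_1\int_0^\tau d(X+\tau'\xi)\,d\tau'.
\]
Hence $\mu$ is locally Lipschitz in the interior of $\Omega$, and almost everywhere
\[
\nabla\mu\cdot\xi\le L(\xi)+\Lambda_1d\qquad\text{for all }|\xi|\le R .
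\]
Set $d_0=1/\Lambda_1$. By \eqref{dual},
\begin{equation}\label{mu}
\nabla\mu\in\mathcal B',\qquad g(\nabla\mu)\le\Lambda_1d\qquad\text{a.e. in }\{0<d<d_0\}.
\end{equation}

\noindent{\it Step 5: Inversion.} Choose $\kappa\in(0,1)$ such that $\kappa\le\pi_1\le\kappa^{-1}$ on $\mathcal B'$. In the bi-Lipschitz coordinates $(d,z)$, the open region $\{0<d<d_0,\ 0<t<T+1\}$ is convex. So $\mu$ extends from it to a Lipschitz function on its closure. By \eqref{trace}, the extension equals $\bar m$ on $\{d=0\}$. Continue it to $d<0$ and to $d>d_0$ as an affine function of $s$ with slope one.

The resulting function is Lipschitz on $\R\times\Sigma$, and $\kappa\le\mu_s\le\kappa^{-1}$. Define $S$ by $\mu(S(m,z),z)=m$. Then $S$ is Lipschitz and satisfies \eqref{S1}. Almost everywhere,
\[
S_m=\frac1{\mu_s},\qquad S_x=-\frac{\mu_x}{\mu_s},\qquad S_t=-\frac{\mu_t}{\mu_s},\qquad\text{so}\qquad S_t+\chi\Big(\frac1{S_m}-S_x\Big)=\frac{g(\nabla\mu)}{\mu_s}.
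\]
If $0<m-\bar m<d_1:=\kappa d_0$, then $0<d\le(m-\bar m)/\kappa<d_0$. Thus \eqref{mu} gives \eqref{S2} with $\Lambda_0=\Lambda_1/\kappa^2$.
\end{proof}

\section{Proof of Proposition \ref{prop_main}}\label{sec_est}

\subsection{Regularization of the barriers}
Let $S$ be given by Proposition \ref{prop_barrier}. Let $\check S$ be the corresponding function for the reflection \eqref{refl} of $\bar U$. We may use the same constants $\kappa,d_1,\Lambda_0$ for both. Set
\[
\eps:=\nu^{2/3}\le\delta .
\]
Let $\omega$ be a probability density that is the square of a function in $C_c^\infty((0,1)^3)$; then $\int|\nabla\omega|^2/\omega<\infty$. For $0\le t\le T$, define
\[
S^+(m,x,t):=\int S\big(m+C_2\eps+\eps y_1,\ x+\eps y_2,\ t+\eps y_3\big)\,\omega(y)\,dy .
\]
Define $\check S^+$ from $\check S$ in the same way, and put $S^-(m,x,t):=\check S^+(-m,-x,t)$.

The constant $C_2$ is chosen as follows. Take $C_1$ so that $S$, $\check S$ and $\bar m$ change by at most $C_1\eps$ when each of their arguments moves by at most $\eps$. Then set $C_2=(1+2C_1+C_1/\kappa)/\kappa$.

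\begin{lemma}\label{lem_reg}
Let $\eps$ be small, and write $\tilde M=m-\bar m(z)$. Then
\begin{gather}
\kappa|\tilde M|\le\max(S^+,S^-)+\bar\phi\le C(|\tilde M|+\eps),\label{reg1}\\
S^+\le S^--\eps\qquad\text{if }\tilde M\le-(C_2-C_1)\eps .\label{reg2}
\end{gather}
Set $k=S^+_m$ and $\alpha=-S^+_x$. There is a function $0\le\mathcal V\le C$ such that
\begin{equation}\label{reg3}
\kappa\le k\le\kappa^{-1},\qquad|\nabla S^+|\le C,\qquad|S^+_{mm}|+|S^+_{mx}|\le C\sqrt{\mathcal V}/\eps,
\end{equation}
and such that, whenever $-(C_2-C_1)\eps<\tilde M\le d_1/2$,
\begin{equation}\label{reg4}
S^+_t+\frac{(1+k\alpha)_+^2}{4k^2}\le\Lambda_0\tilde M+C\eps-c\mathcal V .
\end{equation}
\end{lemma}

\begin{proof}
We have $|S^+(m,z)-S(m+C_2\eps,z)|\le C_1\eps$. So \eqref{S1} gives
\[
S^++\bar\phi\le\kappa^{-1}(\tilde M+C_2\eps)_++C_1\eps,
\]
and, when $\tilde M\ge0$,
\[
S^++\bar\phi\ge\kappa\tilde M+(\kappa C_2-C_1)\eps .
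\]
The same bounds hold for $S^-$, with $-\tilde M$ in place of $\tilde M$. By the choice of $C_2$, they imply \eqref{reg1} and \eqref{reg2}.

Let $\mathcal V$ be the variance of the vector $(S_m,-S_x)$ in the average that defines $S^+$. The mean of this vector is $(k,\alpha)$. Since $\int\pa_{y_1}\omega=0$,
\[
\pa_m(k,\alpha)=-\frac1\eps\int\big((S_m,-S_x)-(k,\alpha)\big)\,\pa_{y_1}\omega\,dy .
\]
The Cauchy-Schwarz inequality then gives \eqref{reg3}.

In the range stated for \eqref{reg4}, all points in the average lie in the region of \eqref{S2}. There the right-hand side of \eqref{S2} is at most $\Lambda_0\tilde M+C\eps$. The Hessian of $(k,\alpha)\mapsto\chi(1/k+\alpha)$ is
\[
\chi''\,(-k^{-2},1)\otimes(-k^{-2},1)+2\chi'k^{-3}\,e_1\otimes e_1,
\]
which is uniformly positive definite on compact subsets of $\{k>0\}$. So Jensen's inequality holds with a gain $c\mathcal V$. Averaging \eqref{S2} and using $\chi(\rho)\ge\rho_+^2/4$, we obtain \eqref{reg4}.
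\end{proof}

\subsection{The continuity argument}
To absorb the term $\Lambda_0\tilde M$ in \eqref{reg4}, we move the barriers by a second anti-derivative of the perturbation. Set
\[
\Psi(x,t):=\int_0^tM(x,s)\,ds,\qquad\text{so that}\qquad\pa_t\Psi=M,\qquad\pa_x\Psi=\psi-\psi_0,
\]
where $\psi_0=\psi(\cdot,0)$. In particular, $\Psi\in C^1$. With $\Lambda:=\Lambda_0/\kappa$, define
\[
G^\pm:=\phi+S^\pm(m-\Lambda\Psi,x,t).
\]
From now on, Lemma \ref{lem_reg} is applied at the point $(m-\Lambda\Psi,x,t)$, so that $\tilde M=M-\Lambda\Psi$.

By \eqref{data} and \eqref{reg1}, we have $G^\pm(\cdot,0)\le C_3\delta$ for some $C_3\ge1$. Set
\[
\beta(t):=C_3\delta\,e^{\lambda t},
\]
where $\lambda\ge\Lambda+1$ will be fixed below. Until the conclusion, constants do not depend on $\lambda$. We choose $\delta_*$ last, so $\beta(T)$ and $\nu$ may be assumed as small as needed.

The functions $G^\pm$ are bounded, and they are Lipschitz in $t$ uniformly in $x$. Let $T^*\in(0,T]$ be the largest time such that
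\begin{equation}\label{boot}
G^\pm\le2\beta\qquad\text{on }\R\times[0,T^*].
\end{equation}

\begin{lemma}\label{lem_boot}
For $t\le T^*$ and all unit intervals $I$,
\begin{equation}\label{cons}
\pa_x\Psi\le3\beta,\qquad|\Psi|\le C\beta,\qquad\int_I(|\psi|+|M|)\,dx\le C\beta,\qquad|M|\le C\beta^{1/2}.
\end{equation}
Moreover, \eqref{main2} holds on $[0,T^*]$.
\end{lemma}

\begin{proof}
By \eqref{reg1} and \eqref{boot},
\begin{equation}\label{onesided}
\psi+\kappa|M-\Lambda\Psi|\le2\beta .
\end{equation}
Since $|\psi_0|\le\beta$, this gives the first bound in \eqref{cons}, and also
\[
\pa_x\Psi+\kappa|\pa_t\Psi|\le3\beta+\kappa\Lambda|\Psi| .
\]
Integrate along the two lines $s\mapsto(x\mp(t-s)/\kappa,\,s)$, $0\le s\le t$. The first bounds $\Psi(x,t)$ from above, and the second bounds it from below. We obtain
\[
\|\Psi(t)\|_{L^\infty}\le\int_0^t\Big(\frac{3\beta(s)}\kappa+\Lambda\|\Psi(s)\|_{L^\infty}\Big)ds .
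\]
As $\lambda\ge\Lambda+1$, Gronwall's lemma gives $|\Psi|\le3\beta/\kappa$.

Now \eqref{onesided} yields $\psi+\kappa|M|\le C\beta$. On the other hand,
\[
\int_I\psi\,dx=\int_I(\pa_x\Psi+\psi_0)\,dx\ge-C\beta .
\]
These two inequalities imply the third bound in \eqref{cons}.

Next, $\pa_xM=n-\bar n\ge-C$. Suppose that $|M(x,t)|=r$. Then $|M|\ge r/2$ on an interval of length $cr$, lying to the right of $x$ if $M(x,t)>0$ and to the left otherwise. Hence $\min(r,r^2)\le C\beta$, which gives the last bound in \eqref{cons}.

Finally, \eqref{cons} and \eqref{data} bound $\int_{-1}^1(|\phi-\phi_0|+|m-m_0|)\,dx$. So \eqref{main2} follows from Lemma \ref{lem_entropy}.
\end{proof}

\subsection{Decay of the exponential functional}
Fix $x_0\in\R$, and set
\[
F^\pm:=\exp\Big(\frac{G^\pm-\beta}{\nu}-\langle x-x_0\rangle\Big).
\]

\begin{lemma}\label{lem_decay}
One can fix $\lambda$, independently of $\nu$, $\delta$ and $x_0$, so that
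\[
\int_\R(F^++F^-)\,dx\le4\qquad\text{for all }t\le T^* .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_exp} to the functions
$S^\pm(m-\Lambda\Psi(x,t),x,t)-\beta(t)-\nu\langle x-x_0\rangle$, and call $\mathcal E^\pm$ the resulting sources. With $\Theta:=k^2+\nu S^+_{mm}$, we find
\[
\mathcal E^+=S^+_t-\Lambda kM-\lambda\beta+\Big(1+k\alpha+\Lambda\Theta\,\pa_x\Psi+\nu k\frac{x-x_0}{\langle x-x_0\rangle}-\nu S^+_{mx}\Big)n-\Theta n^2 .
\]
By \eqref{reg3}, we have $|\Theta-k^2|\le C\nu\sqrt{\mathcal V}/\eps\le C\nu^{1/3}$, so $\Theta\ge\kappa^2/2$. We use $\pa_x\Psi\le3\beta$ and $\nu\le\beta$, and then maximize over $n\ge0$. This gives
\begin{equation}\label{E1}
\mathcal E^+\le S^+_t+\frac{(1+k\alpha)_+^2}{4k^2}-\Lambda kM-\lambda\beta+C\beta+C\frac\nu\eps\sqrt{\mathcal V}.
\end{equation}
In particular, $\mathcal E^+\le C$ everywhere.

By \eqref{cons}, $|\tilde M|\le d_1/2$. Suppose that $\tilde M>-(C_2-C_1)\eps$, so that \eqref{reg4} applies. Since $M=\tilde M+\Lambda\Psi$ and $|\Psi|\le C\beta$,
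\[
\mathcal E^+\le(\Lambda_0-\Lambda k)\tilde M+(C-\lambda)\beta+C\frac\nu\eps\sqrt{\mathcal V}-c\mathcal V .
\]
The first term is at most $C\eps$, because $\Lambda k\ge\Lambda_0$ and $\tilde M\ge-C\eps$. The last two terms add up to at most $C\nu^2/\eps^2=C\eps$. As $\eps\le\beta$, we can fix $\lambda$ so large that
\begin{equation}\label{E2}
\mathcal E^+\le-\eps\qquad\text{where }\tilde M>-(C_2-C_1)\eps .
\end{equation}
The reflection \eqref{refl} exchanges $G^+$ and $G^-$ and changes the sign of $\tilde M$. Hence we may also assume that $\mathcal E^-\le C$ everywhere, and that $\mathcal E^-\le-\eps$ where $\tilde M<(C_2-C_1)\eps$.

At a point where $\tilde M\le-(C_2-C_1)\eps$, inequality \eqref{reg2} gives $F^+\le e^{-\eps/\nu}F^-$. Therefore, for small $\nu$,
\[
F^+\mathcal E^++F^-\mathcal E^-\le F^-\big(Ce^{-\nu^{-1/3}}-\nu^{2/3}\big)\le0 .
\]
The case $\tilde M\ge(C_2-C_1)\eps$ is symmetric. In the remaining case, both sources are negative.

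Thus $F^+\mathcal E^++F^-\mathcal E^-\le0$ everywhere. The fluxes in \eqref{exp} decay exponentially in $x$, so $\int(F^++F^-)\,dx$ is nonincreasing on $[0,T^*]$. At $t=0$, it is at most $2\int e^{-\langle x\rangle}dx\le4$.
\end{proof}

\subsection{Conclusion}
Let $t\le T^*$ and $x_0\in\R$. By \eqref{reg3}, \eqref{cons} and $n>0$,
\[
\pa_xG^+=q+k(n-\Lambda\,\pa_x\Psi)-\alpha\ge-|q|-C .
\]
By \eqref{main2}, $q$ is bounded in $L^2(x_0,x_0+1)$. Hence
\[
G^+(x,t)\ge G^+(x_0,t)-C\nu\qquad\text{for }x_0\le x\le x_0+\nu^2 .
\]
Lemma \ref{lem_decay} then gives
\[
\nu^2\exp\Big(\frac{G^+(x_0,t)-\beta(t)}{\nu}-C\Big)\le4 .
\]
Since $\beta\ge\nu^{2/3}$, we conclude that, for small $\nu$,
\[
G^+(x_0,t)\le\beta(t)+C\nu+2\nu\log\frac1\nu\le\frac32\beta(t).
\]
By reflection, the same bound holds for $G^-$. As $x_0$ is arbitrary, this improves \eqref{boot}, and so $T^*=T$. Since $\beta\le C_3e^{\lambda T}\delta$, Lemma \ref{lem_boot} gives \eqref{main1} and \eqref{main2}. \qed

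\appendix

\section{Existence of the viscous solutions}\label{app}

Global solutions of \eqref{visc} around a weak traveling wave were constructed in \cite{CKV}. Lemma \ref{lem_crude} gives a short proof for arbitrary end states.

\begin{lemma}
Let $\nu>0$, $U_0\in\hat U+H^2(\R)$ and $\inf n_0>0$. Then \eqref{visc} has a unique global solution such that, for every $T>0$,
\begin{equation}\label{class}
U-\hat U\in C([0,T];H^2),\qquad\pa_xn\in L^2(0,T;H^2),\qquad\inf_{\R\times[0,T]}n>0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $v=n-\hat n$ and $w=q-\hat q$, and let $\|\cdot\|$ be the norm of $L^2(\R)$. Given $v\in C([0,T];H^2)\cap L^2(0,T;H^3)$, put $q=q_0+\int_0^t\pa_xn\,ds$ and solve the heat equation with source $\pa_x(nq)$. This map is a contraction on a ball, for a time $T$ that depends only on $\nu$, $\hat U$ and the $H^2$ norm of $U_0-\hat U$. This gives local existence and uniqueness. The maximum principle gives
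\[
n\ge(\inf n_0)\exp\Big(-\int_0^t\|\pa_xq\|_{L^\infty}ds\Big).
\]
It remains to bound the $H^2$ norm on any bounded interval of existence. Constants may now depend on $\nu$, on the data and on the length of the interval.

Since $\phi\ge\phi_0$, Lemma \ref{lem_crude} and Jensen's inequality bound $\int_{-1}^1(|\phi-\phi_0|+|m-m_0|)\,dx$. By Lemma \ref{lem_entropy}, $\|w\|\le C$. Using $\|v\|_{L^\infty}^2\le\|v\|\,\|\pa_xv\|$, we get
\begin{align*}
\frac12\frac d{dt}\|v\|^2+\nu\|\pa_xv\|^2&\le C\big(1+\|v\|+\|v\|_{L^\infty}\big)\|\pa_xv\|+C\|v\|\\
&\le\frac\nu2\|\pa_xv\|^2+C(1+\|v\|^2).
\end{align*}
So $\|v\|$ is bounded, and $\|n\|_{L^\infty}^2+\|\pa_xn\|^2$ is integrable in time. Next,
\begin{multline*}
\frac12\frac d{dt}\big(\|\pa_xn\|^2+\|\pa_xq\|^2\big)+\nu\|\pa_{xx}n\|^2\\
\le\big((1+\|n\|_{L^\infty})\|\pa_xq\|+\|q\|_{L^\infty}\|\pa_xn\|\big)\|\pa_{xx}n\| .
\end{multline*}
Since $\|q\|_{L^\infty}^2\le C(1+\|\pa_xq\|)$, Gronwall's lemma bounds the $H^1$ norm. It follows that
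\[
\|\pa_{xx}(nq)\|\le C\big(1+\|\pa_{xx}n\|+\|\pa_{xx}q\|\big),
\]
and the same energy estimate for the second derivatives bounds the $H^2$ norm.
\end{proof}

\end{document}
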